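\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=2.3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\tr}{tr}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\bS}{\mathbb S}
\newcommand{\bC}{\mathbb C}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\ind}{\mathbf 1}

\begin{document}
\title{Weak Solutions for the Stationary Anisotropic and Nonlocal\\
Compressible Navier--Stokes System for All $\gamma\geq1$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
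We construct weak solutions of the three-dimensional stationary compressible
Navier--Stokes system with pressure $a\rho^\gamma$ for every $\gamma\ge1$, on
the torus and in bounded domains. The viscous stress is linear and coercive.
It may have arbitrarily large anisotropy, bounded measurable coefficients and
a nonlocal part. Earlier results for anisotropic stresses, due to
Bresch--Burtea and Burtea--Szlenk, require $\gamma>3$. The isothermal case
$\gamma=1$ appears to be new even for isotropic viscosity.
\end{abstract}

\section{Introduction}

A steady barotropic flow with density $\rho$, velocity $u$ and total mass $M$
is described by
\begin{equation}\label{NS}
\left\{\begin{array}{l}
\Div(\rho u)=0,\\
\Div(\rho u\otimes u)-\cA u+\nabla p(\rho)=\rho f+g,\\
\rho\ge0,\quad \int_\Omega\rho=M,\quad u\in X,
\end{array}\right.
\qquad p(\rho)=a\rho^\gamma .
\end{equation}
We consider two settings. In the \emph{periodic case},
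$\Omega=\T^3=\R^3/\mathbb Z^3$ and $X$ is the space of $H^1$ vector fields with
zero mean. In the \emph{no-slip case}, $\Omega\subset\R^3$ is a bounded
connected open set of class $C^2$ and $X=H^1_0(\Omega)^3$.

The classical existence theory rests on the effective viscous flux, and hence
on the isotropy of $\cA$. D.~Bresch and C.~Burtea \cite{BB} went beyond it and
solved the periodic problem, with $f=0$, for
\begin{equation}\label{BBop}
\cA u=\mu\Delta u+(\mu+\lambda)\nabla\Div u+\mu\theta\,\partial_{33}u
+\eta*\Delta u+\xi*\nabla\Div u .
\end{equation}
They assume that $\gamma>3$, that $\nabla\eta,\nabla\xi\in L^2$, and that the
quantity
\begin{equation}\label{small}
(1+|\theta|)\,|\theta|\,\mu\,\frac{2\lambda+\mu}{(\lambda+\mu)^2}
\end{equation}
is small. C.~Burtea and M.~Szlenk \cite{BS} dispensed with the smallness of the
anisotropy for local stresses in bounded domains, again for $\gamma>3$ when the
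stress is linear. The exponents of gases lie in $[1,5/3]$ and are not reached
by these results. Our purpose is to treat all $\gamma\ge1$, under the following
hypothesis (H).

\begin{itemize}
\item The constants satisfy $M>0$, $a>0$ and $\gamma\ge1$.
\item The diffusion is $\cA u=\Div\bS[u]$ with
$\bS[u]=\bC(x)\nabla u+\mathcal K\nabla u$. Here $\bC$ is a bounded measurable
field of linear maps of $\R^{3\times3}$, and $\mathcal K$ is a compact linear
operator on $L^2(\Omega)^{3\times3}$.
\item There is $c_0>0$ such that
\begin{equation}\label{coer}
\int_\Omega\bS[v]:\nabla v\ge c_0\int_\Omega|\nabla v|^2
\qquad\text{for all }v\in X.
\end{equation}
\item In the periodic case, $f=0$ and $g\in H^{-1}(\T^3)^3$ has zero mean.
\item In the no-slip case, $f\in L^\infty(\Omega)^3$ and
$g\in H^{-1}(\Omega)^3$. If $\gamma=1$, then $f$ is \emph{potential}, that is,
the gradient of a Lipschitz function.
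\end{itemize}

A \emph{weak solution} of \eqref{NS} is a pair
$(\rho,u)\in L^\gamma(\Omega)\times X$ with $\rho\ge0$, $\int\rho=M$,
$\rho u\in L^1(\Omega)$ and $\rho|u|^2\in L^1_{\rm loc}(\Omega)$, such that
$\int\rho u\cdot\nabla\zeta=0$ for all $\zeta\in C^1(\overline\Omega)$ and the
momentum equation holds in $\mathcal D'(\Omega)$. On the torus, ``loc'' can be
dropped. We write $\tilde b(s)=sb'(s)-b(s)$, and we call a pair
\emph{renormalized} if
\begin{equation}\label{ren}
\Div\big(b(\rho)u\big)+\tilde b(\rho)\Div u=0\quad\text{in }\mathcal D'(\Omega)
\end{equation}
for every $b\in C^1([0,\infty))$ that is constant for large arguments.

\begin{theorem}\label{main}
Assume {\rm(H)}. Then \eqref{NS} has a renormalized weak solution $(\rho,u)$
such that $\rho^\gamma\in L^s_{\rm loc}(\Omega)$ for all $s<6/5$ and
\begin{equation}\label{energy}
\int_\Omega\bS[u]:\nabla u\le\int_\Omega\rho f\cdot u+g(u).
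\end{equation}
In the periodic case with $\gamma>3/2$, one also has
$\rho\in L^{\min\{3(\gamma-1),\,2\gamma\}}(\T^3)$.
\end{theorem}

\begin{remark}
For a coercive operator of the form \eqref{BBop}, Theorem \ref{main} replaces
$\gamma>3$ by $\gamma\ge1$, puts no condition on \eqref{small}, and allows
$\eta,\xi\in L^1$ and $g\in H^{-1}$. See Section \ref{existing}.
\end{remark}

\begin{remark}
For $\gamma>3$, the smallness of \eqref{small} gives in \cite{BB} the better
bounds $\rho\in L^{3(\gamma-1)}$ and $\nabla u\in L^{3(\gamma-1)/\gamma}$. We
neither use nor claim them. As in \cite{BB,BS}, the pressure must be an exact
power. The nonlinear stresses of \cite{BS} are not considered here, and the
case of $\gamma=1$ with a non-potential $f$ is left open.
\end{remark}

The proof has to rule out oscillations and concentrations. For oscillations we
use the transport identity for the pressure defect from \cite{BB0,BB}. It
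contains the product of the pressure with $\Div u$, so its known derivations
need the pressure in $L^2$. This is the origin of the restriction $\gamma>3$.
Our main observation is that only the \emph{fluctuation} of the pressure,
measured by a Young measure, has to be square integrable. This holds for every
$\cA$ in (H), even when the pressure itself is barely better than $L^1$.

For concentrations we test the momentum equation with gradients of convex
functions that have a bounded Hessian. Test functions of this kind were
introduced for the evolution problem by G.~Hong, H.~Peng and C.~Zhu \cite{HPZ},
following D.~Serre \cite{Serre}. They give a small gain of integrability for
the pressure. We then show that the velocity is only logarithmically large
outside a set that carries little kinetic energy. Any gain is therefore enough,
also for $\gamma=1$.

Section \ref{existing} reviews earlier work and discusses \eqref{coer}. Section
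\ref{stab} contains the stability theorem. Approximate solutions are built in
Section \ref{approx}, and Section \ref{proof} gives the uniform estimates and
the proof of Theorem \ref{main}. The tools are collected in the Appendix.

\section{Existing results and energy dissipation for the operator $\cA$}
\label{existing}

\noindent\textit{Existing results.}
For $\cA=\mu\Delta+(\mu+\lambda)\nabla\Div$ in dimension three, the theory
begins with P.-L.~Lions \cite{Lions}, who treated $\gamma>5/3$. E.~Feireisl
\cite{Fe} showed how to renormalize a limit density that is not in $L^2$, and
S.~Novo and A.~Novotn\'y \cite{NN} used this to reach $\gamma>3/2$ for
potential forces. Further progress came from weighted estimates obtained with
radial test functions, see for instance \cite{BN,FSW}. The range $\gamma>1$ was
reached by S.~Jiang and C.~Zhou \cite{JZ} for periodic flows, and by
P.~Plotnikov and W.~Weigant \cite{PW} for the no-slip problem. Our boundary
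weights are modelled on those of \cite{PW}. The steady isothermal problem was
treated in dimension two in \cite{FSW2}. We know of no corresponding large-data
result in dimension three. For the isotropic evolution problem, the recent
preprints \cite{HPZ} and \cite{LZ} obtain $\gamma>4/3$ and $\gamma>9/8$
respectively. We do not rely on their results.

For anisotropic stresses, D.~Bresch and P.-E.~Jabin \cite{BJ} treated the
evolution problem with small anisotropy. Bresch and Burtea used the defect
identity for the quasi-stationary Stokes system \cite{BB0} and then for
\eqref{NS} in \cite{BB}. Burtea and Szlenk \cite{BS}, who trace a formal version
of the identity back to Zhikov and Pastukhova, extended the method to monotone
stresses of growth $r$. In dimension three and for $9/5<r<3$ they require
$\gamma>3(r-1)/(5r-9)$, which is $\gamma>3$ for $r=2$.

\medskip\noindent\textit{Energy dissipation.}
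We use the conventions $(\nabla u)_{ij}=\partial_ju_i$,
$(\Div F)_i=\partial_jF_{ij}$ and $(v\otimes w)_{ij}=v_iw_j$. The operator
\eqref{BBop} corresponds to
\[
\bC Z=\mu Z\operatorname{diag}(1,1,1+\theta)+(\mu+\lambda)(\tr Z)I,
\qquad \mathcal KZ=\eta*Z+(\xi*\tr Z)I .
\]
If $\eta,\xi\in L^1(\T^3)$, then $\mathcal K$ is compact by the
Riemann--Lebesgue lemma. Put
$\mu_k=\mu+\mu\theta k_3^2/|k|^2+\operatorname{Re}\hat\eta(k)$. Parseval's
formula gives
\[
\int_{\T^3}\bS[v]:\nabla v=4\pi^2\sum_{k\ne0}\Big(\mu_k|k|^2|\hat v(k)|^2
+\big(\mu+\lambda+\operatorname{Re}\hat\xi(k)\big)|k\cdot\hat v(k)|^2\Big).
\]
Thus \eqref{coer} holds exactly when $\mu_k$ and
$\mu_k+\mu+\lambda+\operatorname{Re}\hat\xi(k)$ have a positive lower bound.
For $\mu>0$, $\mu+\lambda>0$ and \emph{any} $\theta>-1$, this is the case if
\[
\hat\eta,\hat\xi\ge0\qquad\text{or}\qquad
\|\eta\|_{L^1}+\big(\|\xi\|_{L^1}-\mu-\lambda\big)_+<\mu\min\{1,1+\theta\}.
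\]
In the arXiv version of \cite{BB}, the second alternative is written with
$\frac13\|\xi\|_{L^1}$. It serves there to deduce \eqref{coer}, but that
constant does not guarantee \eqref{coer} when $\mu+\lambda$ is small. We
therefore assume \eqref{coer} itself.

\section{Nonlinear weak stability}\label{stab}

Equi-integrable sequences are always understood to be bounded in $L^1$. In the
no-slip case we regard $\Omega$ as a subset of a flat torus $\T$ of large
period. In the periodic case $\T=\T^3$. On matrix fields over $\T$ we use the
projection on gradients $\cQ=\nabla\Delta^{-1}\Div$, whose properties are
listed in Lemma \ref{CZ}.

\begin{theorem}\label{stability}
Let $a,\gamma,\cA$ be as in {\rm(H)} and let $1<q<3/2$. Suppose that
$\rho_n\ge0$ and $u_n\in X$ satisfy the following conditions.
\begin{itemize}
\item[\rm(i)] $\|u_n\|_{H^1(\Omega)}+\|p(\rho_n)\|_{L^q(\Omega)}\le C$, and
$\rho_n|u_n|^2$ is equi-integrable on compact subsets of $\Omega$.
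\item[\rm(ii)] $\Div(\rho_nu_n\otimes u_n)-\cA u_n+\nabla p(\rho_n)=g_n$ in
$\mathcal D'(\Omega)$, where $\varphi g_n\to\varphi g_\infty$ in $W^{-1,q}(\T)$
for all $\varphi\in C_c^\infty(\Omega)$.
\item[\rm(iii)] $\Div(\rho_nu_n)=\eps_n\Delta\rho_n$ in $\mathcal D'(\Omega)$.
Either all $\eps_n=0$ and the pairs are renormalized, or all $\eps_n>0$,
$\rho_n\in W^{1,4}(\Omega)$ and
\[
\eps_n\|\nabla\rho_n\|_{L^2}\to0,\qquad
\eps_n\int_{\{\rho_n>1\}}\frac{|\nabla\rho_n|^2}{\rho_n}\le C .
\]
\end{itemize}
Then, along a subsequence, $\rho_n\to\rho$ in $L^r(\Omega)$ for $r<\gamma q$
and $u_n\to u$ in $W^{1,r}(\Omega)$ for $r<2$, with $u\in X$. The limit is
renormalized, and it satisfies $\Div(\rho u)=0$ and
$\Div(\rho u\otimes u)-\cA u+\nabla p(\rho)=g_\infty$ in $\mathcal D'(\Omega)$.
\end{theorem}

\noindent\textit{Proof of Theorem \ref{stability}.}
After extraction, $u_n\rightharpoonup u$ in $X$ and $u_n\to u$ a.e., while
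$\rho_n\rightharpoonup\rho$ and $p(\rho_n)\rightharpoonup\bar p$ in $L^q$. By
(i) and the Cauchy--Schwarz inequality, $\rho_nu_n$ is locally equi-integrable.
Lemma \ref{product} gives
\[
m_n:=\rho_nu_n-\rho u\rightharpoonup0,\qquad
\Gamma_n:=\rho_nu_n\otimes u_n-\rho u\otimes u\rightharpoonup0
\qquad\text{in }L^1_{\rm loc}(\Omega).
\]
Hence
\begin{equation}\label{limit}
\Div(\rho u)=0,\qquad \Div(\rho u\otimes u)-\cA u+\nabla\bar p=g_\infty .
\end{equation}
We may assume that $(\rho_n,\nabla u_n)$ generates a Young measure $\nu_x$ in
the variables $(s,Z)\in[0,\infty)\times\R^{3\times3}$. We write $\av{\cdot}$
for integration against $\nu_x$, so that $\av s=\rho$, $\av{p(s)}=\bar p$ and
$\av Z=\nabla u$. Define $V,W\ge0$ by
\[
V^2=\av{|p(s)-\bar p|^2},\qquad W^2=\av{|Z-\nabla u|^2},
\]
and, where both are finite, put
\[
D=\av{(p(s)-\bar p)(\tr Z-\Div u)} .
\]
We know that $\av{|Z|^2}\in L^1(\Omega)$, so $W\in L^2(\Omega)$. At this stage
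$V$ could be infinite. The goal is to show that $V=W=0$. The first step
eliminates the convective term.

\begin{proposition}\label{flux}
Let $F_n=(p(\rho_n)-\bar p)I-\bS[u_n-u]$. For every
$\varphi\in C_c^\infty(\Omega)$, $\cQ(\varphi F_n)\to0$ in measure on $\T$.
\end{proposition}

\begin{proof}
Fix a smooth vector field $v$ and write
\[
\Gamma_n=v\otimes m_n+R_n,\qquad
R_n=(u_n-v)\otimes\rho_nu_n-(u-v)\otimes\rho u .
\]
By (ii), (iii) and \eqref{limit},
\[
\Div\big(\varphi(F_n+R_n)\big)=\varphi(g_n-g_\infty)
+(F_n+\Gamma_n)\nabla\varphi-(m_n\cdot\nabla)(\varphi v)
-\eps_n\varphi v\,\Delta\rho_n .
\]
The first and last terms on the right tend to zero in $W^{-1,q}(\T)$. So do the
other two, because they tend to zero weakly in $L^1$, which embeds compactly in
$W^{-1,q}$ for $q<3/2$. Therefore
\[
\cQ(\varphi F_n)+\cQ(\varphi R_n)\to0\quad\text{in }L^q(\T).
\]
Since $\cQ(\varphi F_n)\in L^q$, the distribution $\cQ(\varphi R_n)$ is an
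$L^q$ function. The weak type $(1,1)$ bound and Lemma \ref{product} give, for
$t>0$,
\[
\limsup_n\big|\{|\cQ(\varphi F_n)|>2t\}\big|
\le\frac Ct\limsup_n\|\varphi R_n\|_{L^1}
\le\frac{2C}t\int|\varphi|\,\rho|u|\,|u-v| .
\]
The field $u$ is integrable for the finite measure $|\varphi|\rho|u|\,dx$.
Hence the last integral can be made arbitrarily small by the choice of $v$.
\end{proof}

The next result takes the place of the effective flux identity.

\begin{proposition}\label{variance}
Almost everywhere in $\Omega$, $V\le CW$ and $D\ge c_0W^2$. In particular
$V\in L^2(\Omega)$ and $D\in L^1(\Omega)$.
\end{proposition}

\begin{proof}
Fix a small ball $B\Subset\Omega$. Along a subsequence, Lemma \ref{FMP}
provides $z_n\in H^1(B)^3$ such that $|\nabla z_n|^2$ is equi-integrable and
$|\{z_n\ne u_n-u\}|\to0$. By Poincar\'e's inequality $z_n$ is bounded in
$H^1(B)$. It tends to zero in measure, hence weakly in $H^1(B)$ and strongly in
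$L^2(B)$. The sequence $\nabla(u_n-u-z_n)$ is bounded in $L^2(B)$ and tends to
zero in measure. Since $\mathcal K$ is compact, it follows that
\[
\bS[u_n-u]-\bC\nabla z_n\to0\quad\text{in }L^q(B).
\]
Let $\varphi\in C_c^\infty(B)$ and $\pi_n=\varphi\,(p(\rho_n)-\bar p)$. By
Proposition \ref{flux},
\begin{equation}\label{meas}
\cQ(\pi_nI-\varphi\bC\nabla z_n)\to0\quad\text{in measure}.
\end{equation}
Set $\sigma_n=\tr\cQ(\varphi\bC\nabla z_n)$. Then
$\|\sigma_n\|_{L^2}\le C\|\varphi\nabla z_n\|_{L^2}$, where $C$ depends only on
$\|\bC\|_{L^\infty}$. The mean of $\pi_n$ tends to zero, so the trace of
\eqref{meas} shows that $\pi_n-\sigma_n\to0$ in measure. This difference is
bounded in $L^q$, whence
\begin{equation}\label{pisigma}
\pi_n-\sigma_n\to0\quad\text{in }L^r(\T),\qquad 1<r<q .
\end{equation}
Thus $(\sigma_n,\nabla z_n)$ and $(\pi_n,\nabla u_n-\nabla u)$ generate the
same Young measure on $B$, and
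\[
\int\varphi^2V^2\le\liminf_n\int\sigma_n^2
\le C^2\lim_n\int\varphi^2|\nabla z_n|^2=C^2\int\varphi^2W^2 .
\]
This proves the first inequality.

Next, $H_n=\sigma_nI-\varphi\bC\nabla z_n$ is bounded in $L^2(\T)$. By
\eqref{meas} and \eqref{pisigma}, $\cQ H_n\to0$ in measure. As
$|\nabla(\varphi z_n)|^2$ is equi-integrable, Vitali's theorem gives
\[
\int_\T H_n:\nabla(\varphi z_n)=\int_\T\cQ H_n:\nabla(\varphi z_n)\to0 .
\]
We now use that $z_n\to0$ in $L^2$, that $\mathcal K$ is compact, and
\eqref{coer} for $\varphi z_n$ (minus its mean in the periodic case):
\[
\int\varphi\,\sigma_n\Div z_n
=\int_\Omega\bS[\varphi z_n]:\nabla(\varphi z_n)+o(1)
\ge c_0\int\varphi^2|\nabla z_n|^2+o(1).
\]
The product $\sigma_n\Div z_n$ is equi-integrable, so its weak limit is given
by the Young measure. We obtain $\int\varphi^2D\ge c_0\int\varphi^2W^2$. As $B$
and $\varphi$ are arbitrary, the proof is complete.
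\end{proof}

We turn to the mass equation. Let $b\in C^2([0,\infty))$ be affine for large
arguments, so that $b'$ and $\tilde b$ are bounded. In both cases of (iii),
\[
\Div(b(\rho_n)u_n)+\tilde b(\rho_n)\Div u_n
=\Div\big(\eps_nb'(\rho_n)\nabla\rho_n\big)-\eps_nb''(\rho_n)|\nabla\rho_n|^2,
\]
the right-hand side being zero if $\eps_n=0$. By Lemma \ref{product},
\begin{equation}\label{avren}
\Div(\av b\,u)+\av{\tilde b(s)\tr Z}
=-\lim_n\eps_nb''(\rho_n)|\nabla\rho_n|^2\quad\text{in }\mathcal D'(\Omega).
\end{equation}
The following proof is Feireisl's argument \cite{Fe}, with the bound $V\in L^2$
in the role of his oscillation defect measure. See \cite{LZ} for a Young
measure version in the isotropic case.

\begin{proposition}\label{renlim}
The pair $(\rho,u)$ is renormalized.
\end{proposition}

\begin{proof}
Let $T$ be smooth and concave, with $T(s)=s$ on $[0,1]$ and $T$ constant on
$[2,\infty)$. For $k\in\{2,4,8,\dots\}$ put $T_k(s)=kT(s/k)$, $t_k=\av{T_k}$
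and $h_k=\av{\tilde T_k(s)\tr Z}$. By \eqref{avren},
\[
\Div(t_ku)+h_k=\omega_k
\]
for a nonnegative measure $\omega_k$. Since
$\sum_k|T_k''(s)|\le Cs^{-1}\ind_{s>1}$, condition (iii) implies
$\sum_k\omega_k(\Omega)<\infty$. Hence $\omega_k(\Omega)\to0$.

Let $b\in C^1([0,\infty))$ be constant on $[L,\infty)$. By Lemma \ref{DL},
\begin{equation}\label{tk}
\Div(b(t_k)u)+\tilde b(t_k)\Div u=-b'(t_k)h_k+\omega_k',
\qquad|\omega_k'|\le\|b'\|_{L^\infty}\,\omega_k .
\end{equation}
We have $0\le\tilde T_k\le T_k\ind_{s>k}$. If $k\ge2L$, $t_k(x)\le L$ and
$s>k$, then $T_k(s)\le2(T_k(s)-t_k(x))$. Therefore
\[
|b'(t_k)h_k|\le C\,\av{|T_k-t_k|^2}^{1/2}\,\av{|Z|^2\ind_{s>k}}^{1/2}.
\]
Define $s_0(x)$ by $p(s_0)=\bar p$. The function $T_k$ is $1$-Lipschitz and
$a|s-s_0|^\gamma\le|p(s)-\bar p|$, so
\[
\av{|T_k-t_k|^2}\le\av{|T_k(s)-T_k(s_0)|^2}\le1+a^{-2}V^2\in L^1(\Omega).
\]
Also $\av{|Z|^2\ind_{s>k}}\to0$ in $L^1(\Omega)$ by dominated convergence. Thus
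the right-hand side of \eqref{tk} tends to zero. Since $t_k\to\rho$ a.e., we
obtain \eqref{ren}.
\end{proof}

Let $P(s)=as^\gamma/(\gamma-1)$ if $\gamma>1$, and $P(s)=as\log s$ if
$\gamma=1$. Set $\Theta=\av{P(s)}-P(\rho)\ge0$. In both cases
\[
sP''(s)=p'(s),\qquad \bar p-p(\rho)=(\gamma-1)\Theta .
\]
We can now recover the relation of \cite{BB}, as an inequality, although
$\bar p\Div u$ need not be integrable.

\begin{proposition}\label{defect}
One has $\Theta\le CV$, so that $\Theta\in L^2(\Omega)$, and
\begin{equation}\label{defectineq}
\Div(\Theta u)+(\gamma-1)\Theta\Div u+D\le0\quad\text{in }\mathcal D'(\Omega).
\end{equation}
\end{proposition}

\begin{proof}
At points where $\rho=0$, the measure $\nu_x$ is carried by $\{s=0\}$ and
$\Theta=0$. Elsewhere put $Y=p(s)/\bar p$, so that $\av Y=1$. If $\gamma>1$,
Bernoulli's inequality gives
\[
\frac{p(\rho)}{\bar p}=\av{Y^{1/\gamma}}^\gamma\ge\av{\min\{Y,1\}}^\gamma
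\ge1-\gamma\av{|Y-1|}\ge1-\frac{\gamma V}{\bar p},
\]
that is, $(\gamma-1)\Theta\le\gamma V$. If $\gamma=1$, we apply Jensen's
inequality to the probability measure $Y\nu_x$ and use $\log(1+t^2)\le t$:
\[
\Theta=\bar p\,\av{Y\log Y}\le\bar p\log\av{Y^2}
=\bar p\log\big(1+V^2/\bar p^{\,2}\big)\le V .
\]

Choose $\chi_k\in C_c((0,\infty))$ with $0\le\chi_k\uparrow1$. Define $b_k$ by
$b_k''=\chi_kP''$ and $b_k(0)=b_k'(0)=0$. This function is convex and affine
for large arguments, and $\tilde b_k(s)=p_k(s):=\int_0^s\chi_kp'$. By
Proposition \ref{renlim} and $\Div(\rho u)=0$, equation \eqref{ren} holds for
$b_k$. We subtract it from \eqref{avren} and get
\begin{equation}\label{thetak}
\Div(\Theta_ku)+\av{(p_k(s)-p_k(\rho))\tr Z}\le0,\qquad
\Theta_k=\av{b_k}-b_k(\rho).
\end{equation}
By Taylor's formula and monotone convergence,
\[
0\le\Theta_k=\Big\langle\int_\rho^s(s-t)\chi_k(t)P''(t)\,dt\Big\rangle
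\uparrow\Theta ,
\]
so $\Theta_ku\to\Theta u$ in $L^1$. Moreover $p_k\to p$ pointwise,
$|p_k(s)-p_k(\rho)|\le|p(s)-p(\rho)|$, and
\[
\av{|p(s)-p(\rho)|^2}=V^2+(\gamma-1)^2\Theta^2\in L^1(\Omega).
\]
By dominated convergence for $d\nu_x\,dx$, the second term of \eqref{thetak}
converges in $L^1(\Omega)$ to
\[
\av{(p(s)-p(\rho))\tr Z}=D+(\gamma-1)\Theta\Div u .\qedhere
\]
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{stability}]
As in \cite{BB}, we renormalize \eqref{defectineq} with
$\beta(z)=(z+h)^{1/\gamma}$, where $0<h\le1$. A nonpositive distribution is a
measure, so Lemma \ref{DL} applies and gives
\[
\Div(\beta(\Theta)u)+\tfrac1\gamma(\Theta+h)^{\frac1\gamma-1}D
\le h(\Theta+h)^{\frac1\gamma-1}\Div u\le h^{1/\gamma}|\Div u| .
\]
In the periodic case we test with $1$. In the no-slip case we test with
cut-offs $0\le\zeta_k\le1$ that equal $1$ at distance greater than $1/k$ from
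$\partial\Omega$ and satisfy $|\nabla\zeta_k|\le Ck$. Then
$\int\beta(\Theta)u\cdot\nabla\zeta_k\to0$, because $\beta(\Theta)\in L^2$ and
$u/\operatorname{dist}(\cdot,\partial\Omega)\in L^2$ by Hardy's inequality.
Since $D\ge0$, we find in both cases
\[
\int_\Omega(\Theta+1)^{\frac1\gamma-1}D\le\gamma h^{1/\gamma}\|\Div u\|_{L^1}.
\]
Letting $h\to0$ gives $D=0$, and then $W=V=0$ by Proposition \ref{variance}. So
$\nu_x$ is the Dirac mass at $(\rho,\nabla u)(x)$. Consequently
$\bar p=p(\rho)$ and $(\rho_n,\nabla u_n)$ converges in measure. The bounds in
(i) give the stated strong convergences.
\end{proof}

\section{Construction of approximate solutions}\label{approx}

Theorem \ref{stability} concerns a pure power law, so the artificial diffusion
and the artificial pressure will be removed together. For $\delta\in(0,1)$ put
\[
\eps=\delta^4,\qquad \Pi(s)=p(s)+\delta s^2,\qquad
f_\delta(u)=\begin{cases}f&\text{if $f$ is potential},\\
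f/(1+\delta|u|)&\text{otherwise}.\end{cases}
\]
The force $f=0$ counts as potential. We look for
$(\rho,u)\in W^{1,4}(\Omega)\times X$ such that
\begin{gather}
\int_\Omega(\eps\nabla\rho-\rho u)\cdot\nabla\zeta=0
\quad\text{for all }\zeta\in H^1(\Omega),\qquad\int_\Omega\rho=M,\label{A1}\\
-\cA u=-\Div(\rho u\otimes u)-\eps\nabla u\nabla\rho-\nabla\Pi(\rho)
+\rho f_\delta(u)+g\quad\text{in }X'.\label{A2}
\end{gather}
Apart from the coupling of the parameters, this is the usual elliptic
regularization, compare \cite{BB,BS}. The first proposition is classical. We
include its proof because the drift is only in $H^1$.

\begin{proposition}\label{mass}
For each $u\in X$, problem \eqref{A1} has a unique solution
$\rho=\rho[u]\in H^1(\Omega)$. It is positive a.e.\ and belongs to
$W^{1,4}(\Omega)$. If $u_k\rightharpoonup u$ in $X$, then
$\rho[u_k]\to\rho[u]$ in $W^{1,4}(\Omega)$.
\end{proposition}

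\begin{proof}
The map $\rho\mapsto\rho u$ is compact from $H^1$ to $L^2$. Hence the bilinear
form in \eqref{A1} defines a Fredholm operator $H^1\to(H^1)'$ of index zero. Its
range annihilates the constants, so its kernel is not trivial.

Let $\rho$ be in the kernel. For $h>0$, the test function
$\zeta=h^{-1}-(h+\rho_+)^{-1}$ gives
\[
\eps\|\nabla\log(1+\rho_+/h)\|_{L^2}\le\|u\|_{L^2}.
\]
If $|\{\rho\le0\}|>0$, Poincar\'e's inequality bounds $\log(1+\rho_+/h)$ in
$L^2$ uniformly in $h$, which forces $\rho_+=0$. The same applies to $-\rho$.
Thus each nonzero element of the kernel has a strict sign a.e. Exactly one of
them has integral $M$.

The choice $\zeta=\rho$ gives
\[
\eps\|\nabla\rho\|_{L^2}\le\|u\|_{L^6}\|\rho\|_{L^3}
\le\|u\|_{L^6}M^{1/5}\|\rho\|_{L^6}^{4/5}.
\]
This bounds $\rho$ in $H^1$ in terms of $\eps$, $M$ and $\|u\|_{H^1}$. By Lemma
\ref{neumann}, $\rho u\in L^3$ gives $\rho\in W^{1,3}\subset L^{12}$, and then
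$\rho u\in L^4$ gives $\rho\in W^{1,4}$, with bounds of the same kind. If
$u_k\rightharpoonup u$, these bounds and uniqueness show that
$\rho[u_k]\to\rho[u]$ uniformly. So $\rho[u_k]u_k\to\rho[u]u$ in $L^4$, and
Lemma \ref{neumann} gives the convergence of the gradients.
\end{proof}

From now on, constants $C$ depend only on $\Omega$ and the data in (H). They
never depend on $\delta$.

\begin{proposition}\label{fixed}
System \eqref{A1}--\eqref{A2} has a solution such that
\begin{gather}
\int\bS[u]:\nabla u\le\int\rho f_\delta(u)\cdot u+g(u),\label{E0}\\
\|\nabla u\|_{L^2}^2+\eps\int(\rho^{\gamma-2}+\delta)|\nabla\rho|^2
\le C(1+\mathcal W),\label{E1}\\
\eps\|\nabla\rho\|_{L^2}+\eps\|\nabla u\nabla\rho\|_{L^1}\le C\delta^{1/2}.
\label{E2}
\end{gather}
Here $\mathcal W=0$ if $f$ is potential, and
$\mathcal W=\min\{M/\delta,\int\rho|u|\}$ otherwise.
\end{proposition}

\begin{proof}
By the Lax--Milgram theorem, $-\cA:X\to X'$ is an isomorphism. Let $\Phi(u)$ be
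the image under $(-\cA)^{-1}$ of the right-hand side of \eqref{A2}, with
$\rho=\rho[u]$. Suppose that $u_k\rightharpoonup u$ in $X$, and let
$\rho_k=\rho[u_k]$. By Proposition \ref{mass}, the terms
$\rho_ku_k\otimes u_k$, $\Pi(\rho_k)$ and $\rho_kf_\delta(u_k)$ converge in
$L^2$. The term $\nabla u_k\nabla\rho_k$ converges weakly in $L^{4/3}$, hence
strongly in $X'$. So $\Phi(u_k)\to\Phi(u)$, and $\Phi:X\to X$ is continuous and
compact.

Let $u=t\Phi(u)$ with $0<t\le1$, and test this equation with $u$. By density,
\eqref{A1} holds for $\zeta=|u|^2/2\in W^{1,3/2}$. Hence
\[
\int\rho u\otimes u:\nabla u-\eps\int(\nabla u\nabla\rho)\cdot u=0 .
\]
Next take $\zeta=\int_0^\rho\chi_k(s)\Pi'(s)s^{-1}ds$ in \eqref{A1}, with
$\chi_k$ as in Proposition \ref{defect}. Letting $k\to\infty$ gives
$\int u\cdot\nabla\Pi(\rho)=\eps\int\rho^{-1}\Pi'(\rho)|\nabla\rho|^2$. Therefore
\[
\frac1t\int\bS[u]:\nabla u+\eps\int(a\gamma\rho^{\gamma-2}+2\delta)|\nabla\rho|^2
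=\int\rho f_\delta(u)\cdot u+g(u).
\]
If $f$ is potential, \eqref{A1} gives
\[
\int\rho f\cdot u=\eps\int f\cdot\nabla\rho
\le\eps\delta\|\nabla\rho\|_{L^2}^2+C\eps/\delta .
\]
Otherwise $\int\rho f_\delta(u)\cdot u\le\|f\|_{L^\infty}\mathcal W$. With
\eqref{coer}, this proves \eqref{E1} uniformly in $t$. Since
$\mathcal W\le M/\delta$, the Leray--Schauder theorem \cite[Theorem 11.3]{GT}
provides a fixed point, and it satisfies \eqref{E0} and \eqref{E1}. Finally,
\eqref{E1} implies $\|\nabla u\|_{L^2}\le C\delta^{-1/2}$ and
$\eps\|\nabla\rho\|_{L^2}\le C\delta$. This gives \eqref{E2}.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{proof}

Let $(\rho,u)$ be given by Proposition \ref{fixed}, and write $\Pi=\Pi(\rho)$.
We treat both settings at once. In the no-slip case let $\cO=\cO'=\Omega$. In
the periodic case, extend all functions periodically to $\R^3$, let $\cO$ be an
open ball containing $[0,1]^3$, and let $\cO'\supset\cO$ be a cube with integer
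vertices. Let $d\in C^2(\overline\cO)$ satisfy $0<d\le1$ in $\cO$ and coincide
with the distance to $\partial\cO$ near $\partial\cO$. Fix $\alpha$ such that
\begin{equation}\label{alpha}
\frac12<\alpha\le\frac{11}{20},\qquad\text{and}\qquad
\alpha<\frac\gamma{\gamma+1}\quad\text{if }\gamma>1 .
\end{equation}
Put
\[
A=\rho u\otimes u+\Pi I,\qquad N=2+\|\nabla u\|_{L^2(\Omega)},\qquad
K=N+\int_\cO d^\alpha\tr A .
\]
The matrix $A$ is symmetric, $A\ge\Pi I\ge0$, and $A\in L^3(\cO)$. In
particular $K$ is finite. We shall show that $K\le C$.

In the periodic case, \eqref{A2} holds in $\mathcal D'(\T^3)$ once the constant
vector $\eps\int_{\T^3}\nabla u\nabla\rho$ is added to its right-hand side. By
\eqref{E2} and the mass constraint, we have in both cases
\begin{equation}\label{test}
\Big|\int_\cO A:\nabla\psi\Big|
\le CN\big(\|\nabla\psi\|_{L^2}+\|\psi\|_{L^\infty}\big)
\qquad\text{for all }\psi\in(H^1_0\cap L^\infty)(\cO)^3 .
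\end{equation}

\subsection{Estimates for the pressure}

\begin{proposition}\label{pressure}
For every ball $B_r\subset\R^3$ of radius $r$ and every measurable set
$E\subset\cO$,
\begin{gather}
\int_\cO\Pi\,d^{\alpha-1}\le CK,\label{P1}\\
\int_{B_r\cap\cO}d^{\alpha+\frac12}\tr A\le CKr,\label{P2}\\
\int_E\Pi\,d^{\alpha+\frac12}\le CK|E|^{1/6},\qquad
\int_E\Pi\le CK|E|^{1/20}.\label{P3}
\end{gather}
\end{proposition}

\begin{proof}
Since $\alpha>1/2$, the field $\psi=d^\alpha\nabla d$ belongs to $H^1_0(\cO)$.
Its gradient is $\alpha d^{\alpha-1}\nabla d\otimes\nabla d+d^\alpha\nabla^2d$,
so \eqref{test} gives
\begin{equation}\label{normal}
\int_\cO d^{\alpha-1}A\nabla d\cdot\nabla d\le CK .
\end{equation}
Near $\partial\cO$ we have $A\nabla d\cdot\nabla d\ge\Pi$, and elsewhere $d$ is
bounded below. This proves \eqref{P1}.

Let $\phi\in C^{1,1}(\R^3)$ be convex, and take
$\psi=d^{\alpha+1/2}\nabla\phi$ in \eqref{test}. Since $A\ge0$,
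\[
d^{\alpha-\frac12}|A\nabla d\cdot\nabla\phi|
\le|\nabla\phi|\,(d^\alpha\tr A)^{1/2}
(d^{\alpha-1}A\nabla d\cdot\nabla d)^{1/2}.
\]
Together with \eqref{normal}, this yields
\begin{equation}\label{convex}
\int_\cO d^{\alpha+\frac12}A:\nabla^2\phi
\le CK\big(\|\nabla\phi\|_{L^\infty}+\|\nabla^2\phi\|_{L^2(\cO)}\big).
\end{equation}
The integrand on the left is nonnegative.

Let $x$ be the centre of $B_r$. First choose the convex function with
$\nabla\phi(y)=(y-x)/\max\{r,|y-x|\}$. Then $\nabla^2\phi=I/r$ in $B_r$. Also
$|\nabla^2\phi|\le C/|y-x|$, which is bounded in $L^2(\cO)$ uniformly in $x$.
This gives \eqref{P2}.

By inner regularity, it suffices to prove \eqref{P3} for compact $E$. Let
$\phi$ be given by Lemma \ref{cap}. Since $0\le\nabla^2\phi\le I$, the
divergence theorem gives
\[
\int_\cO|\nabla^2\phi|^2\le\int_\cO\Delta\phi
\le C\|\nabla\phi\|_{L^\infty}\le C|E|^{1/3}.
\]
On $E$ we have $A:\nabla^2\phi\ge\Pi\Delta\phi\ge\Pi/2$. So \eqref{convex} gives
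the first bound in \eqref{P3}. For the second, let
$\vartheta=2(1-\alpha)/3\ge3/10$. By H\"older's inequality and \eqref{P1},
\[
\int_E\Pi\le\Big(\int_E\Pi\,d^{\alpha+\frac12}\Big)^{\vartheta}
\Big(\int_\cO\Pi\,d^{\alpha-1}\Big)^{1-\vartheta}\le CK|E|^{1/20}.\qedhere
\]
\end{proof}

Applied to superlevel sets, \eqref{P3} bounds $\Pi d^{\alpha+1/2}$ in weak
$L^{6/5}$ and $\Pi$ in weak $L^{20/19}$. As $\rho\le C(1+\Pi)$, we get
\begin{equation}\label{P4}
\|\Pi\|_{L^{21/20}(\cO)}+\|\rho\|_{L^{21/20}(\cO)}\le CK,\qquad
\|\Pi d^{\alpha+\frac12}\|_{L^s(\cO)}\le C_sK\quad(1\le s<6/5).
\end{equation}

\subsection{Estimates for the kinetic energy}

Let $G=(1+|\nabla u|)\ind_{\cO'}$, so that $0<\|G\|_{L^2}\le CN$. Let
$\mathcal MG$ be its Hardy--Littlewood maximal function. For $x\in\cO$ set
\[
\mathfrak m(x)=\sup_{r>0}\frac1r\int_{B(x,r)}G^2,\qquad
\ell(x)=\log\Big(2+\frac{\mathcal MG(x)}{\|G\|_{L^2}}\Big).
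\]
The maximal theorem gives $\int_\cO e^{2\ell}\le C$.

\begin{proposition}\label{kinetic}
Let $\sigma,\tau>0$ satisfy $\sigma+\tau>\alpha+\frac12$. For all $\Lambda>0$,
all measurable $E\subset\cO$ and all $k\ge1$,
\begin{gather}
\int_E\rho|u|^2d^\sigma\le C_{\sigma,\tau}\frac{KN^2}\Lambda
+C\Lambda\int_E\rho\,\ell^2d^{\sigma-\tau},\label{K1}\\
\int_\cO\rho\,\ell^k\le C_k(\log K)^k.\label{K2}
\end{gather}
\end{proposition}

\begin{proof}
\textit{A pointwise bound.} By \cite[Lemmas 7.14 and 7.16]{GT},
\[
|u(x)|\le C\int G(y)|x-y|^{-2}\,dy\quad\text{for a.e. }x\in\cO .
\]
We split this integral in the manner of Hedberg \cite{He}. Let
$R=\operatorname{diam}\cO'$ and $r=Re^{-\ell(x)}$. The ball $B(x,r)$ contributes
at most
\[
Cr\,\mathcal MG(x)\le CR\|G\|_{L^2}\le C\mathfrak m(x)^{1/2}.
\]
By the Cauchy--Schwarz inequality, each annulus $\{t\le|x-y|<2t\}$ contributes
at most $C\mathfrak m(x)^{1/2}$. At most $C\ell(x)$ such annuli cover the rest
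of $\cO'$. Hence
\begin{equation}\label{point}
|u|^2\le C\,\mathfrak m\,\ell^2\quad\text{a.e. in }\cO .
\end{equation}

\textit{The set where $\mathfrak m$ is large.} By Vitali's covering lemma,
$\{\mathfrak m>\Lambda\}$ is covered by balls $B(x_i,5r_i)$ such that the
$B(x_i,r_i)$ are disjoint and $\Lambda r_i<\int_{B(x_i,r_i)}G^2$. Thus
$\sum r_i\le CN^2/\Lambda$, and \eqref{P2} gives
\[
\int_{\{\mathfrak m>\Lambda\}}\rho|u|^2d^{\alpha+\frac12}\le CKN^2/\Lambda .
\]
We apply this with $2^{j\tau}\Lambda$ in place of $\Lambda$ on each layer
$\{2^{-j-1}<d\le2^{-j}\}$, and obtain
\[
\int_{\{\mathfrak m>\Lambda d^{-\tau}\}}\rho|u|^2d^\sigma
\le C\frac{KN^2}\Lambda\sum_{j\ge0}2^{j(\alpha+\frac12-\sigma-\tau)} .
\]
The series converges. On the complementary set, \eqref{point} gives
$|u|^2\le C\Lambda d^{-\tau}\ell^2$. This proves \eqref{K1}.

\textit{The logarithm.} On $\{\ell>t\}$ we have
$\ell^{21k}\le C_ke^{2\ell-t}$. The mass constraint, H\"older's inequality and
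\eqref{P4} give
\[
\int_\cO\rho\,\ell^k\le Ct^k+C_kKe^{-t/21}.
\]
The choice $t=21\log K$ proves \eqref{K2}.
\end{proof}

\begin{proposition}\label{uniform}
One has $K+\mathcal W\le C$. As $\delta$ ranges over $(0,1)$, the functions
$\rho|u|^2d^\alpha$ and $\rho|u|$ are equi-integrable on $\cO$.
\end{proposition}

\begin{proof}
\textit{The bound on $K$.} Since $|\cO\cap\{\rho>L\}|\le C/L$, estimate
\eqref{P3} gives
\[
\int_\cO\Pi\le C(L^\gamma+L^2)+CKL^{-1/20}.
\]
For a large fixed $L$ we get $3\int_\cO\Pi\le C+K/4$. Next use \eqref{K1} with
$E=\cO$, $\sigma=\tau=\alpha$, and $\Lambda$ a large fixed multiple of $N^2$.
With \eqref{K2}, this gives
\[
\int_\cO\rho|u|^2d^\alpha\le K/4+CN^2(\log K)^2 .
\]
Since $\tr A=\rho|u|^2+3\Pi$ and $K\ge N\ge2$, we conclude that
\begin{equation}\label{close}
K\le CN^2(\log K)^2 .
\end{equation}
If $f$ is potential, then $N\le C$ by \eqref{E1}, so $K\le C$. Otherwise
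$\gamma>1$, and $\kappa=(\alpha\gamma+\alpha-1)/(\gamma-1)<1$ by \eqref{alpha}.
H\"older's inequality and \eqref{P1} give
\[
\int_\cO\rho\,d^{-\alpha}
\le\Big(\int_\cO\rho^\gamma d^{\alpha-1}\Big)^{\frac1\gamma}
\Big(\int_\cO d^{-\kappa}\Big)^{1-\frac1\gamma}\le CK^{1/\gamma}.
\]
By the Cauchy--Schwarz inequality,
$\mathcal W\le\int\rho|u|\le CK^{(\gamma+1)/(2\gamma)}$. By \eqref{E1}, $N^2$
obeys the same bound. The exponent is less than $1$, so \eqref{close} gives
$K\le C$, and then $\mathcal W\le C$.

\textit{Equi-integrability.} By \eqref{P4} and the bound on
$\int e^{2\ell}$, the function $\rho\ell^2$ is now bounded in $L^s(\cO)$ for
some $s>1$. In \eqref{K1} with $\sigma=\tau=\alpha$, take first $\Lambda$ large
and then $|E|$ small. This shows that $\rho|u|^2d^\alpha$ is equi-integrable.
Hence $\rho|u|$ is equi-integrable on compact subsets of $\cO$.

It remains to look near $\partial\cO$. By \eqref{P1} and \eqref{alpha},
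$\int_\cO\rho\,d^{-9/20}\le C$. Estimate \eqref{K1} with $\sigma=2/5$,
$\tau=7/10$ and $\Lambda=1$ gives
\[
\int_\cO\rho|u|^2d^{2/5}\le C+C\Big(\int_\cO\rho\,d^{-9/20}\Big)^{2/3}
\Big(\int_\cO\rho\,\ell^6\Big)^{1/3}\le C .
\]
Consequently
\[
\int_{\{d<h\}}\rho|u|\le C\Big(\int_{\{d<h\}}\rho\,d^{-2/5}\Big)^{1/2}
\le Ch^{1/40}.\qedhere
\]
\end{proof}

\subsection{The limit passage $\delta\to0$}

Let $\delta_n\to0$, let $(\rho_n,u_n)$ be the corresponding solutions, and fix
$1<q<21/20$. After extraction, $\rho_n\rightharpoonup\rho$ in $L^q(\Omega)$,
$u_n\rightharpoonup u$ in $X$, and $u_n\to u$ a.e.

We check the hypotheses of Theorem \ref{stability}. Condition (i) follows from
\eqref{P4} and Proposition \ref{uniform}. Condition (iii) follows from
\eqref{E1} and \eqref{E2}, since $\mathcal W\le C$ and
$s^{-1}\le s^{\gamma-2}$ for $s\ge1$. The equation in (ii) holds with
\[
g_n=g+\rho_nf_{\delta_n}(u_n)-\nabla(\delta_n\rho_n^2)
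-\eps_n\nabla u_n\nabla\rho_n+c_n ,
\]
where $c_n=\eps_n\int\nabla u_n\nabla\rho_n$ in the periodic case and $c_n=0$
otherwise. The last two terms tend to zero in $L^1$ by \eqref{E2}. By Lemma
\ref{product}, $\rho_nf_{\delta_n}(u_n)\rightharpoonup\rho f$ in $L^1$. The
sequence $\delta_n\rho_n^2$ tends to zero in measure by the mass constraint,
and it is bounded in $L^{21/20}$. So it tends to zero in $L^q$. Thus (ii) holds
with $g_\infty=\rho f+g$.

By Theorem \ref{stability}, the pair $(\rho,u)$ is renormalized, has mass $M$
and solves the momentum equation. By Proposition \ref{uniform} and Lemma
\ref{product}, $\rho_nu_n\rightharpoonup\rho u$ and
$\rho_nf_{\delta_n}(u_n)\cdot u_n\rightharpoonup\rho f\cdot u$ in $L^1(\Omega)$.
Hence \eqref{A1} passes to the limit for every $\zeta\in C^1(\overline\Omega)$.
The quadratic form in \eqref{coer} is continuous and nonnegative, so it is
weakly lower semicontinuous, and \eqref{E0} gives \eqref{energy}. The local
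$L^s$ bounds for $\rho^\gamma$ follow from \eqref{P4}.

Finally, let $\Omega=\T^3$ and $\gamma>3/2$. Put
$t_*=\min\{2,3(\gamma-1)/\gamma\}>1$, and write $g=\Div G_0$ with $G_0\in L^2$.
The momentum equation gives
\begin{equation}\label{prep}
p(\rho)-\int_{\T^3}p(\rho)=\tr\cQ\big(\bS[u]+G_0-\rho u\otimes u\big).
\end{equation}
If $p(\rho)\in L^t$ with $1<t\le t_*$, then $\rho u\otimes u\in L^{t^\sharp}$,
where $1/t^\sharp=1/(\gamma t)+1/3$. We have $t^\sharp\ge t$, with strict
inequality when $t<t_*$. Start from $t_0=\min\{q,t_*\}$ and set
$t_{j+1}=\min\{t_j^\sharp,t_*\}$. Then $t_j\uparrow t_*$, and by \eqref{prep}
$p(\rho)\in L^{t_j}$ for all $j$. The same formula gives
\[
\|p(\rho)\|_{L^{t_j}}\le C+C\|p(\rho)\|_{L^{t_j}}^{1/\gamma}
\]
with $C$ independent of $j$. Hence $p(\rho)\in L^{t_*}$, and Theorem \ref{main}
is proved. \qed

\appendix
\section{Appendix}

\subsection{Functional analysis tools}

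We use the following standard facts on Young measures \cite{Mu}, on a set of
finite measure. A sequence $y_n$ bounded in $L^1$ has a subsequence that
generates a family of probability measures $\nu_x$. If $H\ge0$ is a
Carath\'eodory function, then $\int\av H\le\liminf\int H(x,y_n)$. If $H(x,y_n)$
is equi-integrable, with any sign, it converges weakly in $L^1$ to $\av H$. Two
sequences whose difference tends to zero in measure generate the same Young
measure. If almost every $\nu_x$ is a Dirac mass, then $y_n$ converges in
measure.

\begin{lemma}\label{product}
On a set of finite measure, let $h_n\rightharpoonup h$ in $L^1$ and $v_n\to v$
a.e., with $v$ finite a.e. If $h_nv_n$ is equi-integrable, then
$h_nv_n\rightharpoonup hv$ in $L^1$.
\end{lemma}

\begin{proof}
The products are weakly precompact by the Dunford--Pettis theorem. By Egorov's
theorem, outside a set of arbitrarily small measure, $v$ is bounded and
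$v_n\to v$ uniformly. There every weak limit equals $hv$.
\end{proof}

\begin{lemma}[Fonseca--M\"uller--Pedregal {\cite[Lemma 1.2]{FMP}}]\label{FMP}
Let $w_n$ be bounded in $H^1(B)^3$, where $B$ is a ball. Along a subsequence,
there are $z_n\in H^1(B)^3$ such that $|\nabla z_n|^2$ is equi-integrable and
$|\{z_n\ne w_n\text{ or }\nabla z_n\ne\nabla w_n\}|\to0$.
\end{lemma}

\begin{lemma}[DiPerna--Lions]\label{DL}
Let $0\le z\in L^2_{\rm loc}$ and $u\in H^1_{\rm loc}$ satisfy
$\Div(zu)=h+\omega$, with $h\in L^1_{\rm loc}$ and $\omega$ a Radon measure. If
$\beta\in C^1([0,\infty))$ has a bounded derivative, then
\[
\Div(\beta(z)u)+\tilde\beta(z)\Div u=\beta'(z)h+\omega',\qquad
|\omega'|\le\|\beta'\|_{L^\infty}|\omega| .
\]
If moreover $\omega\le0\le\beta'$, then $\omega'\le0$.
\end{lemma}

\begin{proof}
Denote mollification at scale $t$ by a subscript. By the commutator lemma
\cite[Lemma II.1]{DL}, $\Div(z_tu)=h_t+\omega_t+r_t$ with $r_t\to0$ in
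$L^1_{\rm loc}$. Multiply by $\beta'(z_t)$ and let $t\to0$. The measure
$\omega'$ is the weak limit of $\beta'(z_t)\omega_t$.
\end{proof}

\begin{lemma}[Helmholtz decomposition, see \cite{SS}]\label{neumann}
Let $2\le s<\infty$, $h\in L^s(\Omega)^3$ and $w\in H^1(\Omega)$. If
$\int(\nabla w-h)\cdot\nabla\zeta=0$ for all $\zeta\in H^1(\Omega)$, then
$\|\nabla w\|_{L^s}\le C_s\|h\|_{L^s}$.
\end{lemma}

In the periodic case this follows from the next lemma.

\subsection{Fourier analysis tools}

On $\T$, set $(\cQ F)_{ij}=\partial_j\Delta^{-1}\partial_kF_{ik}$, with the zero
Fourier mode removed. The following facts belong to classical
Calder\'on--Zygmund theory, see \cite{Gr}.

\begin{lemma}\label{CZ}
The operator $\cQ$ is the orthogonal projection of $L^2(\T)^{3\times3}$ onto
gradients, and $\tr\cQ(\pi I)$ equals $\pi$ minus its mean. For $1<r<\infty$,
\[
\|\cQ F\|_{L^r}\le C_r\|\Div F\|_{W^{-1,r}},\qquad
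\|\cQ F\|_{L^r}\le C_r\|F\|_{L^r},
\]
with $C_r$ locally bounded in $r$. If $F\in L^1$ and the distribution $\cQ F$ is
an integrable function, then $|\{|\cQ F|>t\}|\le C\|F\|_{L^1}/t$ for all $t>0$.
\end{lemma}

The last statement follows from the one for smooth $F$ by mollification.

\subsection{Convex analysis tools}

The next lemma is a version, for sets in $\R^3$, of the periodic test function
of Hong, Peng and Zhu \cite{HPZ}. The cap on the Hessian, the alternative
between a large determinant and a large eigenvalue, and the resulting exponent
$1/6$ all appear in their work, which uses barycentric transport. We give an
independent proof by a fixed point argument.

We need the theorem of Brenier and McCann \cite{Br,Mc}: given two probability
measures on $\R^3$, the first absolutely continuous, there is a convex function
whose gradient pushes the first forward to the second. This gradient is unique
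almost everywhere for the first measure.

\begin{lemma}\label{cap}
For every compact set $E\subset\R^3$ there is a convex function
$\phi\in C^{1,1}(\R^3)$ such that
\[
0\le\nabla^2\phi\le I,\qquad\|\nabla\phi\|_{L^\infty}\le|E|^{1/3},\qquad
\Delta\phi\ge\tfrac12\ \text{ a.e. on }E .
\]
\end{lemma}

\begin{proof}
We may assume $|E|>0$. Choose an open set $U\supset E$ with $|U|\le2|E|$ and a
continuous function $\chi$ with $\ind_E\le\chi\le\ind_U$. Let $B_r$ be the ball
centred at $0$ with $|B_r|=3|E|$, so that $r\le|E|^{1/3}$. Let $B$ be an open
ball containing $E+\overline{B_r}$.

\textit{A transport problem.} Let
$\mathcal C=\{v\in L^2(B)^3:|v|\le r\text{ a.e.}\}$. For $v\in\mathcal C$ put
\[
w_v(y)=\chi(y+v(y))+|E|/|B|,\qquad y\in B .
\]
Let $\nabla\psi_v$ be the Brenier map from $w_v\,dy/\int_Bw_v$ to the uniform
probability measure on $B_r$. The function $\psi_v$ is convex and $r$-Lipschitz
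on $B$. We extend it to $\R^3$ with the same properties, by the formula
$\inf_{z\in B}(\psi_v(z)+r|y-z|)$.

Up to additive constants, every sequence of such functions has a locally
uniformly convergent subsequence. By convexity the gradients then converge
a.e. So the map $v\mapsto\nabla\psi_v$ sends $\mathcal C$ into a compact subset
of itself. If $v_k\to v$ in $L^2$, then $w_{v_k}\to w_v$ in $L^1$, and every
limit point of $\nabla\psi_{v_k}$ solves the transport problem for $w_v$. By
uniqueness the map is continuous. Schauder's theorem gives a fixed point
$v=\nabla\psi$, where $\psi=\psi_v$. We write $w=w_v$.

\textit{The Moreau envelope.} Set
$\phi(x)=\min_y\big(\psi(y)+\frac12|x-y|^2\big)$, and let $J(x)$ be the
minimizer. It is classical \cite{Mo} that $\phi$ is convex and $C^1$, that
$\nabla\phi(x)=x-J(x)$, and that $J$ and $\nabla\phi$ are $1$-Lipschitz.
Moreover, $J(x)=y$ if and only if $x-y\in\partial\psi(y)$. Hence
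$0\le\nabla^2\phi\le I$ and $|\nabla\phi|\le r$. At each point $y$ where $\psi$
is differentiable,
\begin{equation}\label{fibre}
J^{-1}(\{y\})=\{y+\nabla\psi(y)\}.
\end{equation}
In particular $\chi(y+\nabla\psi(y))$ vanishes for a.e.\ $y\notin J(U)$. As
$|J(U)|\le|U|$, we find $\int_Bw\le3|E|=|B_r|$. The transport property then
gives, for every Borel set $Y$,
\begin{equation}\label{push}
\int_{B\cap\{\nabla\psi\in Y\}}w\le|Y| .
\end{equation}

\textit{The lower bound.} Suppose that there is a compact set $E'\subset E$ of
positive measure on which $\nabla^2\phi$ exists and $\Delta\phi<1/2$. On $E'$
all eigenvalues of $\nabla^2\phi$ lie in $[0,1/2)$, so
\[
\det\nabla^2\phi<\tfrac18<\det(I-\nabla^2\phi)=\det\nabla J .
\]
We have $J(E')\subset B$. By \eqref{fibre}, almost every $y\in J(E')$ has a
single preimage $x=y+\nabla\psi(y)$, and it lies in $E'$. For such $y$,
$w(y)\ge1$ and $\nabla\psi(y)=\nabla\phi(x)$. The area formula and
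\eqref{push} with $Y=\nabla\phi(E')$ give
\[
\frac{|E'|}8<\int_{E'}\det\nabla J=|J(E')|\le\int_{J(E')}w
\le|\nabla\phi(E')|\le\int_{E'}\det\nabla^2\phi<\frac{|E'|}8 .
\]
This contradiction proves the lemma.
\end{proof}

\end{document}
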